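\documentclass[a4paper,11pt]{article}
\usepackage[margin=20mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Stable singularities of every genus for the Willmore flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
For every $g\geq0$ we construct an open set of closed immersed surfaces of genus $g$ in $\R^3$ whose Willmore flow becomes singular in finite time. Each of these flows has a unique blow-up, which is a complete minimal surface of genus $g$ with four catenoidal ends. Thus the singularities that survive all small perturbations of the initial surface have unbounded topology. We also realize every Jorge--Meeks $k$-noid as the blow-up of a flow of spheres.
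\end{abstract}

{\small
\noindent\textbf{Keywords and phrases:} Willmore flow, finite time blow-up, generic singularities, minimal surfaces, Jacobi fields.

\noindent\textbf{MSC(2020):} 53E40 (primary); 35B44, 53A10 (secondary)}

\section{Introduction and main results}

Consider an immersion $f\colon\Sigma\to\R^3$ of a closed oriented surface, with unit normal $N$, area measure $\mu$ and second fundamental form $A$. Let $H$ be the mean of the principal curvatures and $A^0$ the trace-free part of $A$. The \emph{Willmore energy} and its $L^2$-gradient flow, the \emph{Willmore flow}, are
\[
\W(f)=\int_\Sigma H^2\dd\mu,\qquad \partial_tf=-(\Delta H+|A^0|^2H)N.
\]
Kuwert--Sch\"atzle \cite{KS02,KS01,KS04} showed that the flow can only break down by concentrating curvature, and that rescaling then produces a complete non-flat Willmore surface, called a \emph{blow-up}. They deduced that spheres with $\W\leq8\pi$ converge to round ones.

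Above this level, Mayer--Simonett \cite{MS02} observed singular behavior numerically. Flows that fail to converge were found in \cite{Bla,DMSS,MBS}, by arguments that do not decide whether the existence time is finite. Very recently, Rupp--Schlierf \cite{RS} proved finite time blow-up for mirror symmetric figure-eight tori of revolution with $\W\leq12\pi$. Their proof needs both symmetries and does not apply to spheres \cite[Remark~3.2]{RS}.

The next questions are which blow-ups occur, and which of them cannot be avoided by perturbing the initial surface. For the mean curvature flow of embedded surfaces, Huisken conjectured that only spheres and cylinders are unavoidable, and this is now a theorem \cite{CM,CCMS,BK}. For the Willmore flow of spheres, Lamm--Nguyen \cite{LN} showed that the only candidate is the catenoid if $\W\leq12\pi$, and that below $16\pi$ only Enneper's surface and trinoids have to be added. To our knowledge, no non-flat surface other than the catenoid has been identified as a blow-up, and no finite time singularity was known to be stable.

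We show that stable singularities exist and that they can have any genus. By a \emph{$k$-noid} we mean a complete connected oriented minimal immersion $X\colon M\to\R^3$, of any genus, with finite total curvature and exactly $k$ ends, all embedded and catenoidal.

\begin{definition}\label{def:model}
A maximal Willmore flow $f\colon[0,T)\times\Sigma\to\R^3$ has a \emph{singularity modelled on $X$} if $T<\infty$ and there are points $\xi(t)\to x_0\in\R^3$ and scales $\eps(t)\to0$ such that, as $t\uparrow T$,
\begin{itemize}
\item[(a)] $(f(t)-\xi(t))/\eps(t)\to X$ locally smoothly and with multiplicity one, up to reparametrization;
\item[(b)] $|A|$ stays bounded outside each neighborhood of $x_0$, and
\[
\lim_{R\to\infty}\limsup_{t\uparrow T}\int_{B_{1/R}(x_0)\setminus B_{R\eps(t)}(\xi(t))}|A|^2\dd\mu=0.
\]
\end{itemize}
\end{definition}

Here and below, integrals over subsets of $\R^3$ are taken over their preimages. No subsequence is taken in (a). In particular, $X$ is the only non-flat blow-up, up to translation and dilation.

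\begin{theorem}[see Theorem \ref{thm:main} below]\label{thm:intro}
Let $\Sigma$ be the closed oriented surface of genus $g\geq0$, and let $\eta>0$. There is a nonempty $C^2$-open set of smooth immersions $f_0\colon\Sigma\to\R^3$ with $\W(f_0)<16\pi+\eta$ such that the Willmore flow of each $f_0$ has a finite time singularity modelled on a $4$-noid of genus $g$.
\end{theorem}

All $g$ handles thus disappear at one point and at one time, and no small perturbation separates them. The value $16\pi$ is optimal for a blow-up with four ends, by the monotonicity formula \cite{Sim}.

Call a $4$-noid \emph{nondegenerate} if the limit normals of its ends span $\R^3$ and every bounded Jacobi field has the form $\ip{N,e}$ with $e\in\R^3$. Theorem \ref{thm:main} gives stable singularities whose models are arbitrarily close to any prescribed nondegenerate $4$-noid. Hence, for \emph{any} dense set of initial data, the resulting blow-ups accumulate at every nondegenerate $4$-noid. Even for spheres there is no finite list of generic models. Our initial surfaces have self-intersections, and we do not know whether they can be chosen embedded.

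With symmetry, the same proof prescribes the model exactly and allows any number of ends.

\begin{theorem}\label{thm:JM}
For all $k\geq3$ and $\eta>0$ there is an immersed sphere with $\W<4\pi k+\eta$ whose Willmore flow has a finite time singularity modelled on the Jorge--Meeks $k$-noid \cite{JM}.
\end{theorem}

The case $k=3$ shows that the threshold $12\pi$ in \cite{LN} is sharp.

The mechanism is as follows. We glue a copy of $X$ of size $\eps$ into a quadruple point of a closed surface. Suppose that the ends of $X$ have normals $N_i$ and logarithmic growth rates $a_i$, and that the copy sits at $\xi$. At unit distance, the four sheets then have heights close to $\ip{\xi,N_i}+a_i\eps|\log\eps|$. Since $\sum a_iN_i=0$, the sum of these heights with weights $a_i$ is positive, wherever the copy is located. We perturb the sheets so that the linearized flow makes this sum negative. Pushing sheets through each other by the flow is also the idea behind \cite{MS03}.

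The main difficulty is to show that the small copy keeps its shape up to the singular time. Turning an end by a fixed angle costs energy of order $1/|\log\eps|$, so energy bounds alone do not prevent it from drifting or breaking into simpler pieces. For the harmonic map flow, blow-ups can indeed be non-unique \cite{Top}. Our main tool is an $L^\infty$-estimate for the operator $\Delta+|A^0|^2$ which is uniform as $\eps\to0$, see Proposition \ref{prop:key}. As in \cite{RS}, translation invariance is what carries information across the necks. The estimate implies a uniform bound $\int_{B_r}H^2\dd\mu\leq Cr^\alpha$ along the flow. This controls the normals of the ends, which in turn determine the $4$-noid. Nondegenerate $4$-noids of every genus are obtained by Traizet's method of opening nodes \cite{Tra}.

\section{Preliminaries}

\subsection{The Willmore flow}

Our sign convention is $\Delta f=2HN$. We put $L=\Delta+|A^0|^2$ and $V=LH$. On a minimal surface, $L$ is the Jacobi operator. For $e\in\R^3$ and compactly supported Lipschitz $\phi$, the identity $\Delta N+|A|^2N=-2\nabla H$ gives
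\begin{equation}\label{eq:transl}
\int\phi\,L\ip{N,e}\dd\mu=2\int\big(H\ip{\nabla\phi,e}+\phi H^2\ip{N,e}\big)\dd\mu.
\end{equation}
Along the flow $\partial_tf=-VN$ we have
\begin{equation}\label{eq:evol}
\partial_t\dd\mu=2HV\dd\mu,\qquad \partial_t(H^2\dd\mu)=-H\,LV\dd\mu,\qquad \frac{\mathrm d}{\mathrm dt}\W=-\int V^2\dd\mu.
\end{equation}
By Gauss--Bonnet, a bound $\int|A|^2\dd\mu\leq E$ is preserved. It implies $\mu(B_r(x))\leq C(E)r^2$ for all balls \cite{Sim}. For $\zeta\in C^1_c(B_r(x))$ and $t<t'$, the Cauchy--Schwarz inequality therefore yields
\begin{equation}\label{eq:slow}
\Big|\int\zeta\dd\mu_{t'}-\int\zeta\dd\mu_t\Big|\leq C(E)\big(\|\zeta\|_\infty+r\|D\zeta\|_\infty\big)(t'-t)^{1/2}\Big(\int_t^{t'}\!\!\int_{B_r(x)}V^2\Big)^{1/2}.
\end{equation}

\begin{theorem}[{\cite[Theorem 1.2]{KS02}, \cite[Theorem 3.5]{KS01}}]\label{thm:KS}
There are $\eps_0,c_0>0$ such that every maximal Willmore flow has the following properties.
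\begin{itemize}
\item[(i)] If $\int_{B_r(x)}|A|^2\dd\mu_t\leq\eps_0$ for all $x$, then $T\geq t+c_0r^4$.
\item[(ii)] If $\int_{B_r(x)}|A|^2\dd\mu_s\leq\eps_0$ for one $x$ and all $s\in[t-c_0r^4,t]\subset[0,T)$, then $|\nabla^mA|\leq C_mr^{-1-m}$ in $B_{r/2}(x)$ at time $t$, for all $m\geq0$.
\end{itemize}
\end{theorem}

\subsection{Minimal surfaces with four ends}

The $i$-th end of a $k$-noid is a graph $y+U_i(y)N_i$ over an exterior domain in the plane $P_i=N_i^\perp$, where $N_i$ is the limit normal. We have $U_i=a_i\log|y|+O(1)$ with $a_i\neq0$, and the fluxes of the ends balance:
\begin{equation}\label{eq:balance}
\sum_ia_iN_i=0.
\end{equation}
For a nondegenerate $4$-noid this is the only linear relation between the $N_i$. Hence any three of them are independent, and
\begin{equation}\label{eq:iso}
\R^3\times\R\to\R^4,\quad(e,\lambda)\mapsto(\ip{e,N_i}+\lambda a_i)_i\quad\text{is an isomorphism.}
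\end{equation}

\begin{proposition}\label{prop:exist}
There are nondegenerate $4$-noids of every genus $g\geq0$. In each genus, their limit normals cover a nonempty open subset of $(\mathbb S^2)^4$.
\end{proposition}

\begin{proof}
\emph{Step 1: a family of Riemann surfaces.} Let $n=g+1$. Take two Riemann spheres with coordinates $z$ and $w$. Choose distinct points $p_0,\dots,p_{n+1}$ in the $z$-plane and $q_1,\dots,q_n$ in the $w$-plane, with $p_1=q_1=0$, and small numbers $s_0,\dots,s_{n+1}\in\C\setminus\{0\}$. Write $\theta=(p,q,s)$. For $1\leq j\leq n$, join the spheres by the neck $(z-p_j)(w-q_j)=s_j$. This gives a compact surface of genus $g$. Its four punctures, with divisor $D$, are the zeros of the local coordinates
\[
\zeta_1=1/z,\qquad\zeta_2=1/w,\qquad\zeta_3=(z-p_0)/s_0,\qquad\zeta_4=(z-p_{n+1})/s_{n+1}.
\]
Let $C_j$ and $C_j'$ be the circles of a small fixed radius $r$ about $p_j$ and $q_j$. For a quadratic differential $Q$ with at most double poles on $D$, consider
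\begin{equation}\label{eq:funct}
\oint_{C_j}(z-p_j)\frac Q{\mathrm dz},\quad\oint_{C_j}\frac Q{\mathrm dz}\quad(0\leq j\leq n+1),\qquad\oint_{C_j'}\frac Q{\mathrm dw}\quad(1\leq j\leq n).
\end{equation}
By the residue theorem, the integrals of the second kind sum to zero, and so do those of the third kind.

If $s$ is small and all integrals \eqref{eq:funct} vanish, then $Q=0$. To see this, let $S$ be the maximum of $|Q/\mathrm dz^2|$ and $|Q/\mathrm dw^2|$ on the respective circles. On the $j$-th neck write $Q=\sum_mb_m(z-p_j)^{m-2}\mathrm dz^2$. Then $b_1=b_0=b_{-1}=0$, and Cauchy's estimate on $C'_j$ gives $|b_{-m}|\leq r^2(|s_j|/r)^mS$. There are no poles at $p_0$ and $p_{n+1}$. Outside the circles, $Q/\mathrm dz^2$ is the sum of the singular parts of these Laurent series, so it is $O(|s|^2S)$. The same holds for $Q/\mathrm dw^2$. Hence $S=0$.

\emph{Step 2: a criterion for the Jacobi fields.} Fix nonzero vectors $F_i\in\R^3$ and $E_i\in\C^3$ with $\sum F_i=0$ and $E_i\cdot E_i=E_i\cdot F_i=0$. Up to a constant, there is a unique harmonic map $X_\theta$ from the punctured surface to $\R^3$ such that $\partial X_\theta$ has principal parts $E_i\dd(1/\zeta_i)+F_i\dd\zeta_i/\zeta_i$. Its Hopf differential $Q_\theta=\partial X_\theta\cdot\partial X_\theta$ has at most double poles. Call $\theta$ \emph{regular} if $Q_\theta=0$, the map $X=X_\theta$ is an immersion, and the derivative of $Q$ at $\theta$ is injective. Then $X$ is a $4$-noid with $N_i$ parallel to $F_i$. We claim that every bounded Jacobi field $\phi$ on $X$ comes from a translation.

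Realize the nearby surfaces by complex structures $J_\theta$ on one smooth surface, keeping the $\zeta_i$ as fixed holomorphic coordinates. Up to constant factors, the integrals \eqref{eq:funct} are the Serre pairings of $Q$ with the Kodaira--Spencer classes of $s_j\partial_{s_j}$, $\partial_{p_j}$ and $\partial_{q_j}$ in $H^1(\mathcal T(-2D))$, where $\mathcal T$ is the holomorphic tangent bundle. By Step 1, the variations of $\theta$ span this space.

The function $\phi$ extends smoothly across the punctures, because the Gauss map does. Near a puncture, the second fundamental form has a double pole and the metric is a smooth positive multiple of $|\zeta_i|^{-4}|\mathrm d\zeta_i|^2$. So the Beltrami differential of the variation $\phi N$ is $\zeta_i^2$ times a smooth one, and it defines a class in $H^1(\mathcal T(-2D))$. Hence there are a variation $\dot\theta$ and a smooth tangent field $Y=O(|\zeta_i|^2)$ such that $\dot X=\phi N+\mathrm dX(Y)$ changes the induced complex structure at the rate $\partial_\theta J(\dot\theta)$. Note that $\dot X$ is bounded.

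Since $\dot X$ preserves $H=0$ to first order, it solves the linearization of $\mathrm d(\mathrm dX\circ J)=0$ for this variation of $J$. So does the bounded map $\partial_\theta X(\dot\theta)$. Their difference is bounded and harmonic, hence constant. An immersion is conformal for its induced complex structure, so $\partial_\theta Q(\dot\theta)=0$. Thus $\dot\theta=0$, the map $\dot X$ is a constant $e$, and $\phi=\ip{N,e}$.

By the implicit function theorem, a regular $\theta$ persists under small admissible changes of $(E_i,F_i)$. Indeed, there are $3n+2$ complex parameters and as many independent integrals \eqref{eq:funct}. Four generic vectors with sum zero span $\R^3$, and their directions can then be varied freely. It therefore suffices to find one regular $\theta$ for one choice of $(E_i,F_i)$.

\emph{Step 3: opening the nodes.} We adapt the method of \cite{Tra}. Write vectors in the components $(x^1+ix^2,x^1-ix^2,x^3)$. Then $\partial X=(\Phi_+,\Phi_-,\Phi_3)$ and $Q=\Phi_+\Phi_-+\Phi_3^2$. Let $\tau>0$ be small, and put $s_j=\tau^2\sigma_j$, $h_0=1$, $h_{n+1}=-1$ and $c_0=c_{n+1}=1$. Choose
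\[
E_1=(1,0,0),\quad F_1=(0,0,-(n+2)\tau),\qquad E_2=(0,1,0),\quad F_2=(0,0,n\tau).
\]
At $p_j$, for $j\in\{0,n+1\}$, choose $F=(\tau^2h_j,\tau^2h_j,\tau)$ and $E=(-\tau^2k_j^2,1,\tau k_j)$. Here $k_j$ is the root of $2k+h_j(1-\tau^2k^2)$ near $-h_j/2$, which ensures $E\cdot F=0$.

We introduce further unknowns $h_j\in\C$ and $c_j\in\R$ for $1\leq j\leq n$, subject to $\sum_1^nh_j=0$ and $\sum_1^nc_j=n$. Let $\Phi$ be the triple of meromorphic forms with the prescribed principal parts and with $\frac1{2\pi i}\oint_{C_j}\Phi=(\tau^2h_j,\tau^2\bar h_j,\tau c_j)$. Such forms depend holomorphically on $\theta$, also at $s=0$ \cite{Tra}. The Laurent terms of order at most $-2$ on one side of a neck come from the regular part on the other side, by substituting $w-q_j=s_j/(z-p_j)$. On compact sets outside the discs in the $z$-plane, this gives
\begin{gather*}
\Phi_+=\mathrm dz+O(\tau^2),\qquad\Phi_3=\tau\sum_{j=0}^{n+1}\frac{c_j\dd z}{z-p_j}+O(\tau^3),\\
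\Phi_-=\tau^2\sum_{j=0}^{n+1}\Big(\frac{\bar h_j}{z-p_j}-\frac{\sigma_j}{(z-p_j)^2}\Big)\mathrm dz+O(\tau^4).
\end{gather*}
In the $w$-plane it gives
\begin{gather*}
\Phi_-=\mathrm dw+O(\tau^2),\qquad\Phi_3=-\tau\sum_{j=1}^{n}\frac{c_j\dd w}{w-q_j}+O(\tau^3),\\
\Phi_+=-\tau^2\sum_{j=1}^{n}\Big(\frac{h_j}{w-q_j}+\frac{\sigma_j}{(w-q_j)^2}\Big)\mathrm dw+O(\tau^4).
\end{gather*}
Join fixed base points of the two planes by a path through the $j$-th neck. Termwise integration of the Laurent series yields
\[
\int(\Phi_++\overline{\Phi_-})=p_j-\bar q_j+\text{const}+O(\tau^2|\log\tau|),\qquad\frac{\operatorname{Re}\int\Phi_3}{2\tau\log\tau}=c_j+O(1/|\log\tau|).
\]
We have $\Phi=\partial X_\theta$ exactly when both quantities are independent of $j$. We impose these conditions, together with the vanishing of the independent integrals \eqref{eq:funct} divided by $2\pi i\tau^2$. This is a square system in $(p,q,\sigma,h,c)$. As $\tau\to0$, it converges in $C^1_{\rm loc}$ to a system equivalent to $c_j=1$, $q_j=\bar p_j$, $\sigma_j=1$ and
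\[
\bar h_j+\sum_{\substack{0\leq l\leq n+1\\l\neq j}}\frac2{p_j-p_l}=0\quad(0\leq j\leq n+1),\qquad h_j=\sum_{\substack{1\leq l\leq n\\l\neq j}}\frac2{q_j-q_l}\quad(1\leq j\leq n).
\]
Eliminate $q_j$ and $h_j$ for $1\leq j\leq n$. Put $m_{jl}=4$ if $1\leq j,l\leq n$, and $m_{jl}=2$ otherwise. The remaining equations say that $p$ is a critical point of
\[
p_{n+1}-p_0-\sum_{j<l}m_{jl}\log(p_l-p_j).
\]
As in Stieltjes' electrostatic problem, this function has a minimum among real $p_0<\dots<p_{n+1}$ with $p_1=0$. Its Hessian $\sum_{j<l}m_{jl}(\dot p_l-\dot p_j)^2/(p_l-p_j)^2$ is real and positive definite when $\dot p_1=0$, so it is also invertible over $\C$. Thus the limit system has a solution with invertible linearization, and so does the full system for small $\tau$. By Step 1, $Q_\theta=0$ there. Moreover, $\partial_\theta Q$ is injective: an element of its kernel, together with the induced variation of $(h,c)$, solves the linearized system.

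Finally, $X_\theta$ is an immersion. Outside the discs, $\Phi_+$ or $\Phi_-$ has no zero. On a neck, the holomorphic function $(z-p_j)\Phi_3/(\tau\dd z)$ equals $1+O(r)+o(1)$ on the boundary, so it has no zero inside. On the discs about $p_0$ and $p_{n+1}$, the same argument applies to $-(z-p_j)^2\Phi_-/(\tau^2\dd z)$.
\end{proof}

From now on, $X\colon M\to\R^3$ is a fixed nondegenerate $4$-noid, and constants may depend on it. Let $\delta_*$ be the absolute constant of Lemma \ref{lem:CZ} below. After shrinking $X$, its ends are graphs over $\{|y|\geq1\}$ with $|U_i|/|y|+|DU_i|\leq\delta_*/2$. Put $\rho_M=|y|$ on these ends and $\rho_M=1$ elsewhere, and let $M_R=\{\rho_M\leq R\}$. Fix a smooth vector field $\nu$ along $X$ with $\ip{\nu,N}>0$ and $\nu=N_i$ on the $i$-th end. We describe nearby surfaces as $X+u\nu$ and set
\[
\|u\|_*=\sup\big(|u|/\rho_M+|\nabla u|\big).
\]
An exterior minimal graph is linear up to $O(\log|y|)$, and the logarithmic term is determined by the flux \cite{Ber}. So if $X+u\nu$ is minimal and $\|u\|_*$ is small, it is again a $4$-noid.

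We call two surfaces \emph{homothetic} if they differ by a translation, a positive dilation and a reparametrization. The next lemma is a local uniqueness statement of the kind proved in \cite{PR}.

\begin{lemma}\label{lem:rigid}
There is $\delta_1>0$ with the following property. If $X+u\nu$ and $X+u'\nu$ are minimal, have the same limit normals, and $\|u\|_*,\|u'\|_*\leq\delta_1$, then they are homothetic.
\end{lemma}

\begin{proof}
Let $\phi=O(1+\log\rho_M)$ be a Jacobi field. On the $i$-th end, $\phi=b_i\log|y|+O(1)$. Green's formula for $\phi$ and $N$ gives $\sum b_iN_i=0$, so $b=\lambda a$ for some $\lambda$. Then $\phi-\lambda\ip{X,N}$ is a bounded Jacobi field. Hence $\phi$ lies in the four-dimensional space $\mathcal J=\{\ip{e+\lambda X,N}\}$. Choose four points of $M$ at which evaluation is injective on $\mathcal J$.

Suppose that $u_j,u_j'$ are counterexamples with norms tending to zero. By the inverse function theorem, after applying a homothety close to the identity to the second surface, $d_j=u_j-u_j'\not\equiv0$ vanishes at the four points. On each end, $d_j=O(\log|y|)$ at infinity, and $d_j$ solves a linear equation $\operatorname{div}(B_jDd_j)=0$ with uniform ellipticity constants.

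Let $\Gamma_j$ be the positive solution on $\{|y|>2\}$ with zero boundary values and unit flux. By \cite{SW}, $\Gamma_j$ is uniformly comparable to $\log|y|$ at infinity, and $d_j$ is its flux times $\Gamma_j$ plus a bounded solution. Bounded solutions obey the maximum principle, and interior estimates control the flux. Thus $|d_j|\leq C(1+\log\rho_M)\sup_{M_3}|d_j|$. A subsequence of $\ip{\nu,N}d_j/\sup_{M_3}|d_j|$ therefore converges to a nonzero element of $\mathcal J$ that vanishes at the four points, a contradiction.
\end{proof}

\subsection{Uniform estimates for surfaces containing a small $4$-noid}

Put $\omega(r)=(1+|\log r|)^{-3}$ and $\Omega(r)=(1+|\log r|)^{-2}$, so that $\sum_{m\geq0}\omega(2^{-m}r)\leq C\Omega(r)$ for $r\leq1$. Define
\[
[H]=\sup_{x\in\R^3,\;0<r\leq1}\omega(r)^{-1}\|H\|_{L^2(B_r(x))}.
\]

\begin{definition}\label{def:close}
An immersion $f$ of a closed surface $\Sigma$ is \emph{$\delta$-close}, with center $\xi$ and scale $\eps>0$, if $|\xi|,\eps<\delta$ and the following hold.
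\begin{itemize}
\item[(C1)] There is an oriented embedding $\iota\colon M_{4/\eps}\to\Sigma$ with $f\circ\iota=\xi+\eps(X+u\nu)$ and $\|u\|_*<\delta$.
\item[(C2)] On each intrinsic unit ball centered outside $\iota(M_{2/\eps})$, the oscillation of $N$ is less than $\delta$.
\item[(C3)] $[H]<\delta$.
\end{itemize}
\end{definition}

We always take $\delta$ small in terms of $X$. Then $\iota(M_{4/\eps})$ consists of the \emph{core} $\iota(M_1)$ and four \emph{sheets}
\[
\xi+y+v_i(y)N_i,\qquad y\in P_i,\quad\eps\leq|y|\leq4,\qquad|v_i|/|y|+|Dv_i|\leq\delta_*.
\]
Let $\rho=\eps$ on the core, $\rho=\min\{|y|,1\}$ on the sheets, and $\rho=1$ elsewhere. Each $p\in\Sigma$ has a neighborhood that is a graph of slope at most $\delta_*$ over a disc of radius $c\rho(p)$ centered at $p$, where $c=c(X)>0$. We call it a \emph{standard disc}. For any graph of slope at most $\delta_*$, the mean curvature equation implies
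\begin{equation}\label{eq:graph}
|\Delta v|\leq\delta_*|D^2v|+3|H|.
\end{equation}

\begin{lemma}\label{lem:CZ}
There is an absolute constant $\delta_*\in(0,\frac1{10})$ with the following property. If $v\in C_c^2(\R^2)$ satisfies $|\Delta v|\leq\delta_*|D^2v|+h$, then on the annuli $\mathcal A_n=\{2^n\leq|y|<2^{n+1}\}$,
\[
\|D^2v\|_{L^2(\mathcal A_n)}\leq C\sum_m2^{-|n-m|/2}\|h\|_{L^2(\mathcal A_m)},\qquad|Dv(0)|\leq C\sum_m\|h\|_{L^2(\mathcal A_m)}.
\]
\end{lemma}

\begin{proof}
The operator $\Delta v\mapsto D^2v$ is bounded on $L^2$ and has a kernel of size $O(|y|^{-2})$. So its norm from $L^2(\mathcal A_m)$ to $L^2(\mathcal A_n)$ is at most $C2^{-|n-m|}$. With $d_n=\|D^2v\|_{L^2(\mathcal A_n)}$, we obtain $d_n\leq C\sum_m2^{-|n-m|}(\delta_*d_m+\|h\|_{L^2(\mathcal A_m)})$. Convolve with $2^{-|n|/2}$ and absorb the $\delta_*$-term. For the second claim, use $|Dv(0)|\leq C\int|D^2v|/|y|\leq C\sum d_n$.
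\end{proof}

\begin{lemma}\label{lem:reg}
Let $f$ be $\delta$-close.
\begin{itemize}
\item[(i)] Suppose that a part of $f$ is the graph of $v$ over a disc $D_s$, with $s\leq1$ and $|Dv|\leq\delta_*$. For an affine function $l$, let $b=s^{-2}\|v-l\|_{L^2(D_s)}+s^{-1}\|D(v-l)\|_{L^2(D_s)}$. Then, for $r\leq s/4$,
\begin{equation}\label{eq:local}
\|D^2v\|_{L^2(r<|y|<2r)}\leq C\big(b(r/s)^{1/2}+[H]\omega(r)\big),\qquad|D(v-l)(0)|\leq C\big(b+[H]\Omega(s)\big).
\end{equation}
\item[(ii)] Such graphs, rescaled to unit size, are precompact in $C^1_{\rm loc}$. If $\|H\|_{L^2}\to0$ along a convergent sequence, then the limit is minimal and the convergence also holds in $W^{2,2}_{\rm loc}$.
\item[(iii)] Let $\beta=[H]+\max_i\sup_{2\leq|y|\leq4}|Dv_i|$. For $\eps\leq r\leq1$ and $\eps\leq|y|\leq|y'|\leq1$,
\begin{align}
\|D^2v_i\|_{L^2(r<|y|<2r)}&\leq C\big((\eps/r)^{1/2}+\beta\omega(r)\big),\label{eq:neckA}\\
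|Dv_i(y)-Dv_i(y')|&\leq C\big((\eps/|y|)^{1/2}+\beta\Omega(|y'|)\big).\label{eq:neckN}
\end{align}
\end{itemize}
\end{lemma}

\begin{proof}
For (i), apply Lemma \ref{lem:CZ} to $v-l$ times a cutoff function that equals $1$ on $D_{s/2}$.

Summing the first estimate in \eqref{eq:local} gives $\|D^2v\|_{L^2(D_r)}\leq C((r/s)^{1/2}+\Omega(r))$. The second estimate, applied at all centers in $D_{r/2}$ together with Poincar\'e's inequality, gives
\begin{equation}\label{eq:osc}
\operatorname{osc}_{D_{r/2}}Dv\leq C\big(\|D^2v\|_{L^2(D_r)}+[H]\Omega(r)\big).
\end{equation}
As $\Omega(r)\leq\Omega(r/s)$, this proves the compactness in (ii). For the convergence in $W^{2,2}_{\rm loc}$, subtract the mean curvature equations and use the interior $L^2$-estimate.

For \eqref{eq:neckA}, cut $v_i$ off to zero across $\{\eps<|y|<2\eps\}$. Then subtract its value at a point with $|y|=3$, and cut off across $\{2<|y|<4\}$. The resulting error terms in \eqref{eq:graph} are supported in these two annuli and have $L^2$-norms at most $C$ and $C\beta$, respectively. Now Lemma \ref{lem:CZ} applies. The case $r<2\eps$ is covered by (i). Summing \eqref{eq:osc} over the dyadic annuli between $y$ and $y'$ gives \eqref{eq:neckN}.
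\end{proof}

Suppose that $\int|A|^2\dd\mu\leq E$, that $\rho\geq\rho_0$ on $f^{-1}(B_r(x))$, and that $r/\rho_0$ is small. By the area bound, at most $C(E)$ graphical discs of radius $r$ cover this set. Hence
\begin{equation}\label{eq:conc}
\|A\|_{L^2(B_r(x))}\leq C(E)\big((r/\rho_0)^{1/2}+\Omega(r)\big).
\end{equation}

We come to the central estimate. The potential of $L$ has size $\eps^{-2}$ on the core, and yet $L$ satisfies the same inequality as the flat Laplacian.

\begin{proposition}\label{prop:key}
There are $\delta_0,C>0$, depending only on $X$, such that on every $\delta_0$-close surface
\begin{equation}\label{eq:key}
\|\phi\|_\infty\leq C\big(s\|L\phi\|_{L^2}+s^{-1}\|\phi\|_{L^2}\big)\qquad\text{for all }\phi\in C^\infty(\Sigma),\ 0<s\leq1.
\end{equation}
\end{proposition}

\begin{proof}
Otherwise there is a sequence of $\delta$-close surfaces with $\delta\to0$, and there are $s$ and $\phi$ with $\|\phi\|_\infty=1$ and $s\|L\phi\|_{L^2}+s^{-1}\|\phi\|_{L^2}\to0$. We suppress the index and pass to subsequences freely.

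\emph{Step 1: local limits.} Consider a graphical disc of radius at most $\frac c2\min\{\rho,s\}$, rescaled to unit size. In $\Delta\phi=L\phi-|A^0|^2\phi$, the first term tends to zero in $L^2$. By \eqref{eq:local},
\[
\sup_y\int_{|y'-y|<r}\big|\log|y'-y|\big|\,|A|^2(y')\dd y'\to0\quad\text{as }r\to0,
\]
uniformly along the sequence. The Green function of $\Delta$ has a uniform logarithmic bound \cite{LSW}, and harmonic functions are uniformly H\"older continuous. Comparison with harmonic functions on small discs thus shows that the functions $\phi$ are locally equicontinuous. Testing the equation shows that they are locally bounded in $W^{1,2}$.

Since $s^{-1}\|\phi\|_{L^2}\to0$, it follows that $\phi\to0$ uniformly on $\{\rho\geq\sigma s\}$ for every $\sigma>0$. In particular, $s/\eps\to\infty$. At scale $\eps$, Lemma \ref{lem:reg}(ii) shows that $\phi$ converges locally uniformly to a bounded Jacobi field on $X$. By nondegeneracy, this field is $\ip{N,e}$ for some $e\in\R^3$.

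Write $Z=\ip{N,e}$ on the surfaces of the sequence. We can choose radii $r_\pm$ with $\eps\ll r_-\ll r_+\ll s$ such that
\begin{equation}\label{eq:bdry}
\sup_{\rho\leq2r_-}|\phi-Z|\to0,\qquad\sup_{\rho\geq r_+/2}|\phi|\to0.
\end{equation}

\emph{Step 2: the necks.} Put $x=f-\xi$ and $\tau=\log|x|$. Let $\mathcal N$ be the part of the four sheets where $r_-\leq|x|\leq r_+$. On $\mathcal N$ we have $|v_i|/|y|+|Dv_i|\to0$. So the integral of $|\nabla\tau|$ over each level circle of $\tau$ tends to $2\pi$, and therefore $\int_{\mathcal N}\Delta\tau\dd\mu\to0$. Moreover,
\[
\Delta\tau=\frac{2\ip{x,N}^2}{|x|^4}+\frac{2H\ip{x,N}}{|x|^2}\geq-\frac{2|H|}{|x|},\qquad S:=\sum_{m\geq0}(1+m)\,\omega(2^{-m}r_+)\to0.
\]
Let $d$ be the distance from $\tau$ to $\{\log r_-,\log r_+\}$. Summing (C3) and \eqref{eq:neckA} over dyadic annuli, we obtain
\begin{equation}\label{eq:small}
\int_{\mathcal N}\Big(|\Delta\tau|+\frac{|A|}{|x|}+d\,|A|^2\Big)\dd\mu\to0.
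\end{equation}

\emph{Step 3: $e=0$.} Let $\chi=\log r_+-\tau$ on $\mathcal N$. Extend it by $\log(r_+/r_-)$ on the side of the core and by zero on the other side. By Green's formula,
\[
\int\chi Z\,L\phi\dd\mu=\int\phi Z\,\Delta\chi+2\int\phi\ip{\nabla\chi,\nabla Z}\dd\mu+\int\chi\phi\,LZ\dd\mu.
\]
The left side tends to zero because $\|\chi\|_{L^2}\leq Cr_+$. The second term on the right tends to zero by \eqref{eq:small}. For the third term we use \eqref{eq:transl}. On the dyadic piece where $\rho$ is comparable to $2^{-m}r_+$, we have $\chi+\|\nabla(\chi\phi)\|_{L^2}\leq C(1+m)$ by Step 1, and $\|H\|_{L^2}\leq C\omega(2^{-m}r_+)$. So the third term is $O(S)$.

The measure $\Delta\chi$ equals $-\Delta\tau\dd\mu$ in the interior of $\mathcal N$. It has line density $-|\nabla\tau|$ on the inner circles and $|\nabla\tau|$ on the outer ones. By \eqref{eq:bdry} and \eqref{eq:small}, the first term on the right tends to $-2\pi\sum_i\ip{N_i,e}^2$. The $N_i$ span $\R^3$, so $e=0$.

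\emph{Step 4: conclusion.} By \eqref{eq:bdry}, $|\phi|$ now attains the value $1$ at a point $p\in\mathcal N$, say $\phi(p)=1$. Rescale by $|x(p)|^{-1}$. The sheet through $p$ converges to a punctured plane, and by Step 1 and \eqref{eq:neckA}, $\phi$ converges to a bounded harmonic function on it. This function is the constant $1$.

Let $\Gamma\geq0$ be the Dirichlet Green function of the interval $[\log r_-,\log r_+]$ with pole $\tau(p)$. Regard it as a function of $\tau$ on this sheet, extended by zero to $\Sigma$. Then $|\Gamma'|\leq1$ and $\Gamma\leq d\leq\chi$ on $\mathcal N$, so $\int\Gamma L\phi\dd\mu\to0$. On the other hand, \eqref{eq:bdry} and \eqref{eq:small} give
\[
\int\Gamma L\phi\dd\mu=\int\phi\,\Delta\Gamma+\int\Gamma|A^0|^2\phi\dd\mu\to-2\pi,
\]
since only the circle through $p$ contributes in the limit. This is a contradiction.
\end{proof}

\section{Proof of the main results}

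We first show that the mean curvature cannot concentrate while the flow is $\delta_0$-close.

\begin{proposition}\label{prop:morrey}
Given $E$, there are $\alpha\in(0,\frac12)$ and $C$ with the following property. Let $f$ be a Willmore flow on $[0,t_0]$, with $t_0\leq1$, which is $\delta_0$-close at all times and satisfies $\int|A|^2\dd\mu\leq E$. Suppose that $\int|f-x_0|^{-2\alpha}H^2\dd\mu\leq\kappa^2$ at $t=0$, for all $x_0\in\R^3$. Then, for all $x_0$ and $0<r\leq1$,
\begin{gather}
\int_{B_r(x_0)}H^2\dd\mu_{t_0}\leq C\kappa^2r^\alpha,\label{eq:morrey}\\
\int_0^{t_0}\Big(\big\|(1+|f-x_0|)^{-\alpha}V\big\|_{L^2}^2+\big\|(1+|f-x_0|)^{-\alpha}H\big\|_\infty^2\Big)\dd t\leq C\kappa^2.\label{eq:diss}
\end{gather}
In particular, $[H]\leq C\kappa$ on $[0,t_0]$.
\end{proposition}

\begin{proof}
Put
\[
R=(t_0-t+r^4)^{1/4},\quad\varrho=(|x-x_0|^2+R^2)^{1/2},\quad\gamma=\varrho^{-\alpha},\quad\phi=\gamma H,\quad I(t)=\|\phi\|^2,
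\]
where $\|\cdot\|$ is the $L^2$-norm. By \eqref{eq:evol},
\[
I'=\frac\alpha{2R^2}\int\frac{\phi^2}{\varrho^2}\dd\mu-\int\gamma V\Big(\gamma^{-1}L(\gamma\phi)+2\ip{D\log\gamma,N}H\phi\Big)\dd\mu.
\]
Both $\gamma V=\gamma L(\gamma^{-1}\phi)$ and the expression in brackets differ from $L\phi$ by at most
\[
C\alpha\big(R^{-1}|\nabla\phi|+R^{-1}|H\phi|+R^{-2}|\phi|\big).
\]
Integration by parts and \eqref{eq:key} with $s=R/2$ give
\[
\|\nabla\phi\|^2+\|H\phi\|^2\leq\|\phi\|\|L\phi\|+CE\|\phi\|_\infty^2\leq C\big(R^2\|L\phi\|^2+R^{-2}I\big).
\]
So for small $\alpha$, and with $C$ independent of $\alpha$,
\[
I'+\frac14\big(\|\gamma V\|^2+\|L\phi\|^2\big)\leq\frac{C\alpha^2}{R^4}I+\frac\alpha{2R^2}\int\frac{\phi^2}{\varrho^2}\dd\mu.
\]
Let $K\geq2$. If $KR>1$, the right side is at most $CK^4I$. If $KR\leq1$, we split the last integral at $|x-x_0|=KR$. The area bound and \eqref{eq:key} with $s=KR$ give
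\[
\frac1{R^2}\int\frac{\phi^2}{\varrho^2}\dd\mu\leq\frac{C\log K}{R^2}\|\phi\|_\infty^2+\frac I{K^2R^4}\leq C\log K\Big(K^2\|L\phi\|^2+\frac I{K^2R^4}\Big).
\]
Choose first $K$ large and then $\alpha$ small. In both cases we obtain
\[
I'+\frac18\big(\|\gamma V\|^2+\|L\phi\|^2\big)\leq\Big(\frac\alpha{4R^4}+C\Big)I.
\]
Since $I(0)\leq\kappa^2$ and $\int_0^{t_0}R^{-4}\dd t\leq\log(2/r^4)$, Gronwall's inequality gives $I\leq C\kappa^2r^{-\alpha}$. At time $t_0$ we have $\gamma^2\geq(2r^2)^{-\alpha}$ on $B_r(x_0)$, which proves \eqref{eq:morrey}. For \eqref{eq:diss}, take $r=1$, integrate in time, and apply \eqref{eq:key} with $s=1$.
\end{proof}

The general form of Theorem \ref{thm:intro} places the singularity at a quadruple point of an arbitrary closed surface.

\begin{theorem}\label{thm:main}
Let $X\colon M\to\R^3$ be a nondegenerate $4$-noid. Let $f_*\colon\Sigma_*\to\R^3$ be an immersion of a closed oriented, possibly disconnected surface such that $f_*^{-1}(0)$ consists of four points, with normals $N_1,\dots,N_4$. Form $\Sigma$ by removing discs about these points and gluing in $M_1$.

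Then for every $\eta>0$ there is a nonempty $C^2$-open set of smooth immersions $f_0\colon\Sigma\to\R^3$ with $|\W(f_0)-\W(f_*)|<\eta$ such that the flow of each $f_0$ has a singularity modelled on a $4$-noid $X+u\nu$ with $\|u\|_*<\eta$. Near the singular point, the surfaces converge as measures to four $C^1$ discs through that point.
\end{theorem}

We construct the initial data and then prove two lemmas. Let $E=1+\int_{\Sigma_*}|A|^2\dd\mu+\int_M|A|^2\dd\mu$, and take $\alpha$ from Proposition \ref{prop:morrey}. The kernel of $e^{-\Delta^2/4}$ on $\R^2$ is continuous and positive at the origin. So there is a radial function $\psi\in C_c^\infty(\{0<|y|<1\})$ with
\begin{equation}\label{eq:psi}
(e^{-\Delta^2/4}\psi)(0)<0.
\end{equation}
Let $\kappa_j\downarrow0$ and $\eps_j=\kappa_j^2$. Near the origin, $\kappa_j^{-1/\alpha}f_*$ consists of the graphs of four functions $z_i^*$ over $\{|y|\leq5\}\subset P_i$, with $C^2$-norms $O(\kappa_j^{1/\alpha})$. Over $\{|y|\leq2\}$, replace them by the core $\eps_jX|_{M_1}$ and the graphs of
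\[
\chi(y)\,\eps_jU_i(y/\eps_j)+(1-\chi(y))z_i^*(y)+\kappa_ja_i\psi(y),\qquad\eps_j\leq|y|\leq2.
\]
Here $\chi\in C_c^\infty(D_2)$ is a cutoff function with $\chi=1$ on $D_1$. On the new part, $|H|\leq C\kappa_j$. As $j\to\infty$, the resulting immersions of $\Sigma$ have the following properties.
\begin{itemize}
\item[(I1)] They are $o(1)$-close, $\int|A|^2\dd\mu<E$, and $\W\to\W(f_*)$.
\item[(I2)] $\sup_{x_0}\int|f-x_0|^{-2\alpha}H^2\dd\mu\leq C\kappa_j^2$.
\item[(I3)] Their area measures converge to the sum of the area measures of the $P_i$. After arbitrary translations, every subsequential limit is supported in finitely many planes.
\item[(I4)] The height of the $i$-th sheet over $P_i$, divided by $\kappa_j$, converges to $a_i\psi$ locally uniformly in $P_i\setminus\{0\}$.
\end{itemize}
Choose $C^2$-neighborhoods $\mathcal U_j$ of these immersions so small that (I1)--(I4) hold for every sequence of elements of the $\mathcal U_j$. Let $f_j$ be the maximal flows, with existence times $T_j$, of an arbitrary such sequence. It suffices to prove the conclusions of Theorem \ref{thm:main} for $f_j$ with $j$ large. Since the sequence is arbitrary, they then hold on all of $\mathcal U_j$ for large $j$.

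\begin{lemma}[The $4$-noid keeps its shape]\label{lem:trap}
There are $\delta_j\to0$ such that $f_j(t)$ is $\delta_j$-close for all $t<\min\{T_j,1\}$. For fixed $R$ and large $j$, the sheets continue as graphs over the $P_i$ beyond $B_R(0)$, and together with the core they cover $f_j(t)^{-1}(B_R(0))$.
\end{lemma}

\begin{proof}
Fix $\delta\leq\min\{\delta_0,\delta_1\}$, small compared with the angles between distinct planes $P_i$. Let $t_j\leq\min\{T_j,1\}$ be maximal such that $f_j(t)$ is $\delta$-close for all $t<t_j$. By (I1) and continuity, $t_j>0$. Take arbitrary times $t_j'\in[0,t_j)$. We show that a subsequence of $f_j(t'_j)$ is $o(1)$-close.

By Proposition \ref{prop:morrey}, $[H]\leq C\kappa_j$. By \eqref{eq:slow} and \eqref{eq:diss}, property (I3) also holds at the times $t_j'$. Consider standard discs whose radii stay bounded below. By Lemma \ref{lem:reg}(ii), after translation they subconverge in $C^1_{\rm loc}$ to a minimal disc. This disc lies in finitely many planes, so it is flat. Hence (C2) holds with $o(1)$ in place of $\delta$. It also follows that $\eps\to0$, since the normal has a definite oscillation on the core.

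Let $\xi\to\xi_\infty$. On $\{0<|y|\leq4\}$, each $v_i$ converges locally in $C^1$ to a linear function of slope at most $C\delta$. Its graph, translated by $\xi_\infty$, lies in one of the planes $P_l$. By the choice of $\delta$, this plane is $P_i$. So $v_i\to0$, and $\xi_\infty\in\bigcap P_i=\{0\}$. In particular $\beta\to0$, and \eqref{eq:neckN} gives
\begin{equation}\label{eq:slope}
|Dv_i(y)|\leq C(\eps/|y|)^{1/2}+o(1)\qquad\text{uniformly for }\eps\leq|y|\leq4.
\end{equation}
By Lemma \ref{lem:reg}(ii), the functions $u$ in (C1) subconverge in $C^1_{\rm loc}(M)$ to some $u_\infty$. The surface $X+u_\infty\nu$ is minimal and $\|u_\infty\|_*\leq\delta$. By \eqref{eq:slope}, its limit normals are the $N_i$. By Lemma \ref{lem:rigid}, it is a reparametrization of $e+\lambda X$ for some $e\in\R^3$ and $\lambda>0$.

Replace $\xi$ by $\xi+\eps e$ and $\eps$ by $\lambda\eps$. The rescaled surfaces now converge to $X$ in $C^1_{\rm loc}$, and \eqref{eq:slope} controls them on the ends. So (C1) holds with $\|u\|_*\to0$. Here we use that the sheets continue as almost flat graphs beyond $|y|=4$.

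Thus $f_j(t)$ is $o(1)$-close, uniformly for $t<t_j$. Suppose that $t_j<\min\{T_j,1\}$ for a large $j$. Then the flow is smooth near $t_j$, so $H$ is bounded and $\eps$ is bounded below there. By continuity, (C1)--(C3) hold with the constant $\delta$ for a short time beyond $t_j$. This contradicts the maximality of $t_j$.

Finally, by (C2) the sheets continue over any fixed disc when $j$ is large. They account for all of the limit measure in (I3). Any further point with image in $B_R(0)$ would contribute an additional standard disc of definite area, which is impossible.
\end{proof}

\begin{lemma}[Finite time blow-up]\label{lem:finite}
For large $j$ we have $T_j<1$.
\end{lemma}

\begin{proof}
Suppose that $T_j\geq1$ along a subsequence. We drop the index $j$. For $0\leq t<1$, write the sheets as graphs $y+z_i(y,t)N_i$ over the fixed planes $P_i$. By Lemma \ref{lem:trap}, their domains exhaust $P_i\setminus\{0\}$ and $Dz_i\to0$ locally, uniformly in $t$.

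\emph{Step 1: linearization away from the origin.} We have $\partial_tz_i=-V\sqrt{1+|Dz_i|^2}$. So (I4) and \eqref{eq:diss} bound $z_i(t)/\kappa$ in $L^2_{\rm loc}(P_i\setminus\{0\})$, uniformly in $t$. By \eqref{eq:graph}, \eqref{eq:local} and $[H]\leq C\kappa$, it is also bounded in $W^{2,2}_{\rm loc}$ and $C^1_{\rm loc}$. In particular, $\beta\leq C\kappa$.

Along a subsequence, $z_i/\kappa\to w_i$ locally uniformly on $(P_i\setminus\{0\})\times[0,1)$, and
\begin{equation}\label{eq:w}
w_i(\cdot,0)=a_i\psi,\qquad\int_0^1\!\!\int_{P_i}(1+|y|)^{-2\alpha}|\partial_tw_i|^2\dd y\dd t\leq C.
\end{equation}
Moreover, $H/\kappa\rightharpoonup h_i:=\frac12\Delta w_i$ and $V/\kappa\rightharpoonup-\partial_tw_i$. By \eqref{eq:diss}, $h_i(\cdot,t)$ is bounded near the origin for almost every $t$.

Divide $V=\Delta H+|A^0|^2H$ by $\kappa$ and test it with a function supported away from the origin. The surface Laplacian of the test function converges in $L^2$ to its flat Laplacian. The cubic term contributes $O(\kappa^2)$, by \eqref{eq:diss} and the $W^{2,2}$-bound. Hence
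\begin{equation}\label{eq:lin}
\partial_tw_i+\Delta h_i=0,\qquad\Delta w_i=2h_i\qquad\text{in }(P_i\setminus\{0\})\times(0,1).
\end{equation}

\emph{Step 2: the heights near the origin.} Fix $t$, and let $m_i(r)$ be the mean of $v_i$ over $\{|y|=r\}$. By (C1) and the divergence theorem, for $\eps\leq r\leq1$,
\[
\int_{|y|=r}\frac{\partial_rv_i}{\sqrt{1+|Dv_i|^2}}=2\pi\eps(a_i+o(1))+2\int_{\eps<|y|<r}H\dd y=2\pi\eps(a_i+o(1))+O(\kappa r).
\]
By \eqref{eq:neckN}, $|Dv_i|\leq C((\eps/r)^{1/2}+\kappa)$ on this circle. Therefore
\[
m_i'(r)=(a_i+o(1))\frac\eps r+O\big(\kappa+(\eps/r)^{3/2}\big).
\]
Since $m_i(\eps)=O(\eps)$, the mean height of the circle over $P_i$ is, for fixed $r$,
\[
\ip{\xi,N_i}+m_i(r)=\ip{\xi,N_i}+(a_i+o(1))\,\eps|\log\eps|+O(\kappa r).
\]
The constant in the last term is independent of $r$. For $r=1$ the left side is $O(\kappa)$ by Step 1. So \eqref{eq:iso} gives $|\xi|+\eps|\log\eps|\leq C\kappa$. Along a further subsequence, depending on $t$, let $\xi/\kappa\to e(t)$ and $\eps|\log\eps|/\kappa\to\lambda(t)$. Then
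\begin{equation}\label{eq:mean}
\frac1{2\pi r}\int_{|y|=r}w_i(\cdot,t)=\ip{e(t),N_i}+\lambda(t)a_i+O(r),\qquad\lambda(t)\geq0.
\end{equation}

\emph{Step 3: removing the singularity.} For almost every $t$, the function $w_i(\cdot,t)$ lies in $L^2(D_1)$ by \eqref{eq:w}, and it has bounded Laplacian on the punctured disc. Near the origin it is thus a $W^{2,2}$-function plus a multiple of $\log|y|$. By \eqref{eq:mean}, this multiple is zero. Also, $h_i(\cdot,t)$ is bounded and its Laplacian on the punctured disc lies in $L^2$, so its singularity is removable too. Hence \eqref{eq:lin} holds on all of $P_i\times(0,1)$.

By \eqref{eq:w}, $w_i$ is a continuous curve of tempered distributions. Taking Fourier transforms gives $w_i(\cdot,t)=a_ie^{-t\Delta^2/2}\psi$. Let $r\to0$ in \eqref{eq:mean}, multiply by $a_i$ and sum over $i$. By \eqref{eq:balance},
\[
(e^{-t\Delta^2/2}\psi)(0)=\lambda(t)\geq0.
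\]
For $t=\frac12$ this contradicts \eqref{eq:psi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a large $j$, and write $f=f_j$ and $T=T_j<1$. Each $f(t)$ is $\delta_j$-close, with some center $\xi(t)$ and scale $\eps(t)$. If $\eps(t_n)$ were bounded below for some $t_n\uparrow T$, then \eqref{eq:conc} and Theorem \ref{thm:KS}(i) would extend the flow beyond $T$. So $\eps(t)\to0$.

\emph{The limit surface.} By \eqref{eq:slow}, the measures $\mu_t$ have a limit $\mu_T$. Along any sequence $t_n\uparrow T$, the centers subconverge to a point $x_0$. By Lemma \ref{lem:reg}, the sheets subconverge to graphs $S_i$ through $x_0$. These have slope at most $C\delta_j$ over $P_i$, and they are $C^1$ across $x_0$ by \eqref{eq:neckN}. In $B_1(0)$, the measure $\mu_T$ is the sum of their area measures. It determines each $S_i$, because the tangent planes distinguish the four graphs. Any three of the $N_i$ are independent, so $x_0$ is the only common point of the $S_i$. Thus $x_0$ and the $S_i\cap B_1(0)$ do not depend on the sequence.

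Property (b) of Definition \ref{def:model} now follows from \eqref{eq:conc}, Theorem \ref{thm:KS}(ii) and \eqref{eq:neckA}.

\emph{Uniqueness of the blow-up.} By Lemma \ref{lem:reg}(ii), the surfaces $(f(t_n)-\xi(t_n))/\eps(t_n)$ subconverge in $C^1_{\rm loc}$ to a minimal surface $X+u\nu$ with $\|u\|_*\leq\delta_j$. In \eqref{eq:neckN} put $y=\eps(t_n)Y$. Let first $n\to\infty$, and then $|Y|\to\infty$ and $y'\to0$. This shows that the limit normals of $X+u\nu$ are the normals of the $S_i$ at $x_0$. By Lemma \ref{lem:rigid}, all these limits are homothetic to one of them, say $X'$. After changing $\xi(t)$ by $O(\eps(t))$ and $\eps(t)$ by a bounded factor, the rescaled surfaces converge to $X'$ in $C^1_{\rm loc}$ as $t\uparrow T$. The multiplicity is one by Lemma \ref{lem:trap}.

\emph{Smooth convergence.} Let $t_n\uparrow T$ and $s_n\in[t_n-\eps(t_n)^4,t_n]$. The energy dissipated on these intervals tends to zero. So by \eqref{eq:slow}, $(f(s_n)-\xi(t_n))/\eps(t_n)$ also converges to $X'$ in the sense of measures. If $\eps(s_n)/\eps(t_n)\to0$, then \eqref{eq:neckA} would force this limit to lie in finitely many planes, which is false. Hence there is $c>0$ such that $\eps(s)\geq c\,\eps(t)$ for all $t$ near $T$ and $s\in[t-\eps(t)^4,t]$. Now \eqref{eq:conc} and Theorem \ref{thm:KS}(ii) give $|\nabla^mA|\leq C_m\eps(t)^{-1-m}$ at time $t$. So the convergence to $X'$ is locally smooth.

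For large $j$ we have $\delta_j<\eta$, and the energy bound follows from (I1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Let $X$ be a nondegenerate $4$-noid of genus $g$, as in Proposition \ref{prop:exist}. Let $f_*$ consist of the four unit spheres with centers $N_i$, oriented by their inner normals. Then $\W(f_*)=16\pi$ and $\Sigma$ has genus $g$. Apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:JM}]
Let $X$ be the Jorge--Meeks $k$-noid. It has genus zero and Gauss map $z\mapsto z^{k-1}$, so its bounded Jacobi fields are the functions $\ip{N,e}$, see \cite{MR}. Both $X$ and $N$ are equivariant under the symmetry group $G$ of a regular $k$-gonal prism. This group fixes no nonzero vector and permutes the ends transitively. The stabilizer of the $i$-th end fixes only the line $\R N_i$. Let $f_*$ consist of the $k$ unit spheres with centers $N_i$, oriented by their inner normals.

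We run the preceding proof with $G$-equivariant surfaces, an equivariant field $\nu$, radial cutoff functions, and center $\xi=0$. The flow preserves equivariance by uniqueness. The assumption that there are four ends with spanning normals, and the restriction to invariant functions, matter only in the following places.

\begin{enumerate}
\item In Lemma \ref{lem:rigid}, an invariant Jacobi field of logarithmic growth has the same coefficient at all ends. Invariant bounded Jacobi fields vanish. So $\mathcal J$ is spanned by $\ip{X,N}$, and the lemma holds with dilations alone and one evaluation point.
\item Proposition \ref{prop:key} holds for invariant $\phi$, since invariance already gives $e=0$ in Step 1.
\item In Proposition \ref{prop:morrey}, replace $\gamma=\varrho^{-\alpha}$ by its sum over the $G$-orbit of $x_0$, so that $\phi=\gamma H$ is invariant. The bounds $|D\gamma|\leq\alpha\gamma/R$ and $|D^2\gamma|\leq C\alpha\gamma/R^2$ persist. The term $\int\phi^2\varrho^{-2}\dd\mu$ is replaced by at most $|G|$ terms of the same form.
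\item In Lemma \ref{lem:trap} and (I3), opposite ends have the same plane $P_i$ when $k$ is even. We count this plane twice and distinguish the two sheets by their opposite normals.
\item In Lemma \ref{lem:finite}, the bound $\eps|\log\eps|\leq C\kappa$ follows from $\xi=0$ and $a_i\neq0$, without \eqref{eq:iso}.
\item In the proof of Theorem \ref{thm:main}, the discs $S_i$ need not be identified. We have $x_0=0$, and by symmetry every limit $X+u\nu$ has limit normals $N_i$. By the first item, it is a dilate of $X$.
\end{enumerate}
Thus, for large $j$, the flow has a singularity modelled on $X$ itself. The initial energies tend to $\W(f_*)=4\pi k$.
\end{proof}

\section*{AI declaration}
The arguments and the text of this paper were produced by an AI model, taking \cite{RS} as a starting point.

\end{document}
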